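# Bounds with exponent 5/4 for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that an elliptic curve over a number field of degree $d$ has $O_\varepsilon(d^{5/4+\varepsilon})$ rational torsion points. The proof compares an upper and a lower bound for the height of a point of small degree on a modular curve of arbitrary level.

## 1 Introduction

Let $B(d)$ be the largest order of $E(K)_{tors}$, where $E$ is an elliptic curve over a field $K$ of degree $d$. It is finite [Merel 96], and [Parent 99] makes it effective by bounding each prime power that divides the exponent. Those bounds grow exponentially in $d$, as does Oesterlé's bound $(1+3^{d/2})^2$ for primes. They rest on Kamienny's formal immersion criterion at the cusps, which is also used in the recent proof of [Yap 26].

A polynomial bound has long been conjectured, and the expected order of $B(d)$ is $d\log\log d$ (see [Clark-Pollack 18]). Polynomial bounds are known for integral $j$ [Hindry-Silverman 99] and for rational $j$ ([Clark-Pollack 18], [Bourdon 26]). A linear bound for primes follows from conjectures on analytic ranks [Derickx-Stoll 25].

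We prove unconditionally that
$$B(d)\ll_\varepsilon d^{5/4+\varepsilon}$$
(Corollary 4). This bounds the order of the whole group. We do not reach the expected exponent $1+\varepsilon$ in general. We obtain it when the height of $j(E)$ is at least $d^2$.

## 2 Outline of the proof

Fix $1/2<\alpha<1$, and consider a sequence of pairs $(K,E)$ along which $|E(K)_{tors}|^\alpha/[K:\mathbb Q]\to\infty$. We may assume that $E[2]\subset E(K)$.

For a finite group $\Gamma\subset(\mathbb Q/\mathbb Z)^2$, let $X_\Gamma/\mathbb Q$ be the compactified modular curve of pairs $(E,\iota:\Gamma\hookrightarrow E)$. Each group $\Gamma$ between $E[2]$ and $E(K)_{tors}$ gives a closed point $D$ of $X_\Gamma$. Choose $\Gamma$ so as to maximize $|\Gamma|^\alpha/\deg D$, and write
$$\Gamma\simeq\mathbb Z/M\times\mathbb Z/N\ \ (M\mid N),\quad Q=MN,\quad d=\deg D,\quad R=Q/d,\quad h=h(j(E)),$$
where $h(\cdot)$ is the absolute logarithmic height. Then $Q\to\infty$ and $R\ge Q^{1-\alpha}$. By maximality, for every $\Gamma'\subset\Gamma$,
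$$\text{at most } O([\Gamma:\Gamma']^\alpha)\text{ points of } D \text{ have the same image in } X_{\Gamma'}.\tag{1}$$

We write $A\lesssim B$ for $A\le Q^{o(1)}B$. Curves with integral $j$ have $O(d\log 2d)$ torsion points [Hindry-Silverman 99]. So $j(E)$ is not integral, and $E$ has no complex multiplication.

The curve $X_\Gamma$ has $\varphi(M)$ geometric components. Let $X$ be one of them, and let $D_0=D\cap X$, of degree $d_0=d/\varphi(M)\lesssim N/R$. The degree of $X$ over the $j$-line is $V_0\asymp QN$. It has $\lesssim Q$ cusps, being dominated by $X_1(Q)$.

By Manin-Drinfeld, all cusps of a component have the same class $\xi$ modulo torsion. Let $\langle x,y\rangle$ be the Néron-Tate pairing of $x-\xi$ and $y-\xi$, extended bilinearly. We use Kato's theorem [Kato 04, Cor. 14.3] in the following form.

**(K)** *If a cuspidal representation $\pi$ of $GL_2$ occurs in $\mathrm{Pic}^0(X_\Gamma)(\mathbb Q)\otimes\mathbb C$, then $L(\tfrac12,\pi)=0$.*

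The lower bounds for $h$ come from the places of bad reduction.

**Proposition 1** *We have $h\gg NR$. If $M\le RQ^{-\eta}$ for a fixed $\eta>0$, then $h\gtrsim NR^2$.*

Next, the sum of the conjugates is much smaller than its terms would suggest.

**Proposition 2** *We have $\langle D_0,D_0\rangle\lesssim d_0h/R$.*

Let $\mathcal G$ be the group, modulo $\pm1$, of automorphisms of $\Gamma$ that are trivial on $\Gamma[2]$ and preserve $X$. It has order $\gtrsim M^2N$ and acts freely away from the cusps. The scalars congruent to $1$ modulo $M$ form a central subgroup $\mathcal Z$ of order $\gtrsim N/M$. Two translates of $D_0$ are either equal or disjoint.

**Proposition 3** *Let $S\subset\mathcal G$ stabilize $D_0$, and put $\delta=d_0/|S|$. If $D_0$ has at least $r$ translates under the normalizer of $S$, then*
$$h\lesssim\frac{QR}{\min(r,Q)}\max(1,\delta/R)^2.$$

These three statements give the result.

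**Corollary 4** *Let $E$ be an elliptic curve over a field $K$ of degree $d$, and let $\varepsilon>0$.*

1. *We have $|E(K)_{tors}|\ll_\varepsilon d^{5/4+\varepsilon}$.*
2. *If $h(j(E))\ge d^2$, then $|E(K)_{tors}|\ll_\varepsilon d^{1+\varepsilon}$.*

**Proof** Take a sequence as above and a small $\eta>0$. Put $L=\max(M,R)$. Proposition 3 gives
$$h\lesssim R+\frac{N^2}{R^3}+\frac{QR}r+\frac{QN^2}{R^3\,r|S|^2}.$$
Let $S_0$ be the full stabilizer of $D_0$. Put $z=|S_0\cap\mathcal Z|$ and $s=|S_0|/z$, so that $sz\le d_0\lesssim N/R$.

- If $s\le MLzQ^\eta/R$, take $S=S_0\cap\mathcal Z$ and $r=|\mathcal G|/|S_0|$. Then $r\gtrsim M^2R$ and $r|S|^2\gtrsim Q^{1-\eta}R/L$.
- Otherwise $z^2\lesssim NQ^{-\eta}/(ML)$. Take $S=S_0$ and $r=|\mathcal Z|/z$. Then $r\gtrsim LQ^\eta$ and $r|S|^2\gtrsim Ns^2/M\ge Q$.

In both cases $R+QR/r$ is smaller than $NR$ by a power of $Q$. Since $h\gg NR$, we get
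$$h\lesssim N^2LQ^\eta/R^4.\tag{2}$$

The right side is at most $d^2Q^\eta/R$, which is $o(d^2)$ for $\eta<1-\alpha$. As $\alpha$ is arbitrary, this proves the second assertion.

For the first, take $\alpha=4/5-\eta$, so that $R^5\ge Q^{1+5\eta}$. If $M>RQ^{-\eta}$, then (2) and $h\gg NR$ give $R^5\lesssim Q^{1+2\eta}$. Otherwise (2) and $h\gtrsim NR^2$ give $R^5\lesssim NQ^\eta$. Both are impossible. $\square$

**Remarks** For $M$ bounded, the argument reads $NR^2\lesssim h\lesssim N^2/R^3$. To get the exponent $1+\varepsilon$ one must exclude this range of heights, which we cannot do.

Several ideas are borrowed.

- The first half of Proposition 1 is a form of Runge's method, as in [Bilu-Parent 11].
- Its second half uses products of Eisenstein series, as in [Borisov-Gunnells 01] and [Kato 04].
- Proposition 2 starts from Mumford's gap inequality [Mumford 65].
- Proposition 3 uses the divisors of [Vojta 91] and Bost's method of slopes.

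## 3 Green functions

Let $Y$ be the quotient of $X(N)$ by a subgroup of $\Gamma(2)$, and let $V$ be its degree over the $j$-line. Sums over places carry the usual weights.

At an archimedean place $v$, let $\mu_v$ be the pull-back of the Fubini-Study measure, normalized to have mass one. At a finite place, pull back the Gauss point instead. Let $g_v(x,y)$ be the symmetric Green function with $\int g_v(x,\cdot)\,d\mu_v=0$. For a rational function $f$ we have Jensen's formula
$$\log|f(x)|_v=\int\log|f|_v\,d\mu_v-g_v(x,\operatorname{div}f).\tag{3}$$

Put $\lambda=\sum_vg_v$. Define $\lambda(x,x)$ by removing the singularities with one algebraic local parameter at $x$.

A cusp $c$ of width $w_c$ lies in a standard disc, given by $\operatorname{Im}\tau>1$ or by $|j|_v>1$, with coordinate $q^{1/w_c}$. Let $p_v(x,c)$ be the Green function of this disc with pole at $c$, extended by zero.

**Lemma 5** *There are constants $c_v\ge0$ with $\sum_vc_v\ll\log N$, and a function $h(x)=h(j(x))+O(1)$ of $j(x)$, such that:*

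1. *$g_v(x,y)\ge-c_v/V$ and $g_v(x,c)\ge p_v(x,c)-c_v/V$;*
2. *$\sum_cw_c\,|g_v(x,c)-p_v(x,c)|\ll c_v$;*
3. *$\langle x,y\rangle=(h(x)+h(y))/V-\lambda(x,y)$.*

**Proof** The Green function of a quotient is the sum over the covering group. So it suffices to prove the first inequality on $X(N')$, where $N'=\operatorname{lcm}(N,12)$.

Let $v$ be archimedean. The Fubini-Study measure is dominated by the hyperbolic measure, so Selberg's bound $3/16$ gives a uniform spectral gap. The heat kernel $k_t$ is positive and at most that of the sphere. With the area normalized to be $V$, we therefore have $|k_t-1/V|\ll e^{-ct}$ for $t\ge1$. Hence $g_v$, a positive multiple of $\int_0^\infty(k_t-1/V)\,dt$, is at least $-O(\log V)/V$.

For $v\nmid N'$, the function $g_v$ is an intersection multiplicity, so it is nonnegative.

Now let $v\mid p$, with $p^k\Vert N'$. The model of [Katz-Mazur 85] over $\mathbb Z[\mu_{N'}]$ is regular. Its fibre has $n\asymp p^k$ reduced components, all passing through the $s\gg V/p^{3k}$ supersingular points. The minimum of $g_v$ is attained at a pair of components.

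On components, and in units of $\log p/\varphi(p^k)$, the function $g_v(\cdot,i_0)$ is the solution $G$ of the graph Laplace equation with $\sum_l G(l)=0$. All edge weights are at least $s$. At a minimum $i$ we get $s\sum_l(G(l)-G(i))\le1/n$, so $G(i)\ge-1/(n^2s)$. This is the required bound.

The second inequality of 1 follows from the minimum principle in the disc, where the potential of $\mu_v$ is $O(1/V)$. It implies 2, because $\sum_cw_c(g_v-p_v)$ is bounded at infinity and zero at finite places.

Assertion 3 is Néron's formula for $\langle x-j^*(\infty)/V,\ y-j^*(0)/V\rangle$. The terms involving a fibre of $j$ are computed on the $j$-line. $\square$

**Lemma 6** *If $Y$ has $o(V)$ cusps and $h(x)/N\to\infty$, then $\langle x,x\rangle\ge(1/6-o(1))h(x)$.*

**Proof** Let $y$ run over the other $V/6-1$ points of the fibre of $Y\to X(2)$ through $x$. Since $X(2)$ has genus zero,
$$\langle x,x\rangle=-\sum_y\langle x,y\rangle\ge\sum_y\lambda(x,y)-h(x)/3.$$

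If $x$ lies in the disc of $c$, then $w_c/2-1$ of the points $y$ are rotations of $x$. They satisfy $g_v(x,y)\ge p_v(x,c)-c_v/V$, with a further loss of $O(1)$ at infinity.

Now $\sum_{v,c}w_c\,p_v(x,c)=h(x)+O(1)$. For each $c$, Lemma 5 gives $\sum_vp_v(x,c)\le(h(x)+O(\log N))/V$. Thus $\sum_y\lambda(x,y)\ge(1/2-o(1))h(x)-O(N)$. $\square$

## 4 Proof of Proposition 1

At a cusp we have $\iota(P)=\zeta_Pq^{\psi(P)}$ with $\psi\in\Gamma^\vee=\operatorname{Hom}(\Gamma,\mathbb Q/\mathbb Z)$. The width of the cusp is the order of $\psi$.

Let $\Omega$ be the set of $\psi$ of order $N$, modulo sign, so that $|\Omega|\gtrsim Q$. Each $\psi\in\Omega$ gives a Galois orbit $c_\psi$, with one cusp on each component. Define $n_\psi$ by
$$\log n_\psi=2\sum_{p\text{ prime}}p_p(D,c_\psi).$$
By Tate's uniformization, $n_\psi$ is a positive integer. A given prime divides at most $d$ of the $n_\psi$.

**The first bound.** By Lemma 5, the number $n=\lambda(D_0,c)=d_0(h+O(1))/V_0$ does not depend on the cusp $c$.

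A pole of $j(E)$ contributes at least $\frac12\log2$ to a Galois orbit of at most $N$ cusps. Since $d_0/V_0\lesssim1/(QR)$, Lemma 5(1) gives $n\gg1/N$. By Lemma 5(2),
$$\sum_{\psi\in\Omega}\Big|\varphi(M)n-\sum_vp_v(D,c_\psi)\Big|\lesssim d/N.$$
The archimedean term vanishes for all but $d$ of the $\psi$. So, with $\lesssim Q/\sqrt R$ exceptions,
$$0<\log n_\psi=(2+o(1))\varphi(M)n\asymp\frac{h+O(1)}{NR}.\tag{4}$$
As $n_\psi\ge2$, this proves $h\gg NR$.

For the second bound, assume $M\le RQ^{-\eta}$, that is, $d\le NQ^{-\eta}$. Fix a small $\varepsilon>0$. We shall find two distinct $n_\psi$ that are very close $\ell$-adically.

**Choice of $\ell$.** There is a prime $\ell\nmid N$ with $\ell\le Q^\varepsilon$ such that $n_{\ell\psi}\ne n_\psi$ for a proportion at least $1/(10e)$ of $\Omega$, where $e=\lceil1/\varepsilon\rceil$.

Suppose not. Then each product $m$ of $e$ such primes, all below $(N/2)^{1/e}$, satisfies $n_{m\psi}=n_\psi$ for nine tenths of $\Omega$. There are $\gtrsim N$ such products. So some value $n_\psi>1$ occurs $\gtrsim N$ times, which is more than $d$.

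**An identity of $\ell$-adic integrals.** Let $T(E,\iota)=\sum_{|C|=\ell}(E/C,\iota)$ and $S(E,\iota)=(E,\ell\iota)$. By Eichler-Shimura, the divisors $D^+=TD$ and $D^-=D+\ell SD$ have the same reduction modulo $\ell$.

For $P\in\Gamma\smallsetminus0$, let $s_P$ be the Eisenstein series of weight one attached to $\iota(P)$. It is defined over $\mathbb Z[1/N]$. Its constant term at a cusp is $a_P+b_P$, where:

- $a_P=B_1(\psi(P))$, with $B_1$ the odd sawtooth function;
- $b_P=0$ unless $\psi(P)=0$, and in that case $b_P$ depends only on $\zeta_P$.

Extend this notation linearly to odd $\mathbb Z_\ell$-combinations $f$ of elements of $\Gamma$. We view the products $s_fs_{f'}$ as differentials.

The cuspidal part of such a product involves only representations with $L(\frac12,\pi)\ne0$. This is the usual Rankin-Selberg computation ([Borisov-Gunnells 01]; see [Jacquet 72] for arbitrary level). The $s_P$ lie in representations $1\boxplus\chi$. Unfolding one factor shows that the Petersson product against $\pi$ is $\overline{L(\frac12,\pi)}$ times a twisted central value and entire local factors.

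By (K), this cuspidal part has $\ell$-adic integral zero from $D^-$ to $D^+$.

Let $\sigma_1,\sigma_2$ replace $f,f'$ by $[\ell]f,[\ell]f'$ respectively, and put
$$\omega(f,f')=(T-\sigma_1-\ell\sigma_2)(T-\sigma_2-\ell\sigma_1)\,s_fs_{f'}.$$

On constant terms we have $T=\sigma+\ell\sigma'$ and $S=\sigma\sigma'$. Here $\sigma$ multiplies $\psi$ by $\ell$, and $\sigma'$ raises $\zeta|_{\ker\psi}$ to the power $\ell$. The two factors defining $\omega$ therefore kill $a_fb_{f'}$ and $b_fa_{f'}$. The operator $T-1-\ell S=(\sigma-1)(1-\ell\sigma')$ kills $b_fb_{f'}$.

So $(T-1-\ell S)\omega(f,f')$ has constant term $(1-\ell)(\sigma-1)F$, where
$$F=(\sigma-1)u\cdot(\sigma-1)u',\qquad u=(\sigma-\ell)a_f,\quad u'=(\sigma-\ell)a_{f'}.$$

Eisenstein series of weight two are logarithmic derivatives of modular units. Normalize units by requiring their norm to the $j$-line to be $1$. This normalization commutes with $T$ and $S$.

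For $\psi\in\Omega$, let $U_\psi$ be the normalized unit, with rational exponents, whose divisor is $Nc_\psi$ minus a multiple of $j^*(\infty)$. By (3),
$$\log|U_\psi(SD)/U_\psi(D)|_p=N\big(g_p(D,c_\psi)-g_p(D,c_{\psi/\ell})\big).$$

At a prime $p\mid N$, the component of the special fibre of $X(N)$ that contains a cusp depends only on the kernel of its character. Hence the discs of $c_\psi$ and $c_{\psi/\ell}$ have the same boundary points at every $p$, and we may replace $g_p$ by $p_p$.

Thus $U_\psi(SD)/U_\psi(D)=(n_{\psi/\ell}/n_\psi)^{N/2}$ in $\mathbb Q^\times\otimes\mathbb Q$. When $F$ is supported on $\Omega$, we obtain
$$\int_{D^-}^{D^+}\omega(f,f')=\frac{(1-\ell)N}2\sum_{\psi\in\Omega}F(\psi)\,q_\psi,\qquad q_\psi=\log_\ell\frac{n_{\psi/\ell}}{n_\psi}.\tag{5}$$

**The left side of (5) has small rank.** Put $k=20\lfloor RQ^{-4\varepsilon}\rfloor$. Consider two congruent divisors in a residue disc, with equations $P$ and $P+\ell P'$. The integral between them of an integral regular differential $\varpi$ is
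$$\pm\sum_{i\ge1}\frac{(-\ell)^i}{i}\operatorname{Res}\big(\varpi\,(P'/P)^i\big).$$
It is divisible by $\ell^{k/2}$ whenever $P^k$ divides $\varpi$.

Require $s_f$, $s_{[\ell]f}$ and $s_{[\ell^2]f}$ to vanish on $kT^iD^-$ for $i\le2$, and at the cusps congruent to points of these divisors. These are $O(k\ell^3d)=O(Q^{1-\varepsilon})$ linear conditions on $f$. When they hold, (5) vanishes modulo $\ell^{k/2}$ for every $f'$.

The square matrix $(B_1(\psi(P)))$ is invertible over $\mathbb Q$ on odd functions. Indeed, up to a constant, it is the Fourier transform composed with $\sum_{m\ge1}[m]/m$. The latter is triangular for the filtration by the order of $P$, with eigenvalues $L(1,\chi)\neq0$.

By Hadamard's inequality, the determinant has $\ell$-adic valuation $\lesssim Q$. So the image of $f\mapsto u$ contains $\ell^{k/10}$ times a saturated submodule of corank $\lesssim Q/k$. It follows that the bilinear form (5) in $(u,u')$ has rank $\lesssim Q^{1-\varepsilon}$ modulo $\ell^{k/4}$.

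Let $e_\psi$ be the odd function supported on $\pm\psi$ with $e_\psi(\psi)=1$. For $u=e_\psi$ and $u'=e_{\ell\psi}$, the function $-F$ is the indicator of $\pm\psi$. Restrict to a set of characters no two of which differ by a factor $\pm\ell^i$ with $|i|\le2$. The form is then diagonal, and its entries are unit multiples of the $q_\psi$.

Hence $\ell^{k/4}$ divides all but $\lesssim Q^{1-\varepsilon}$ of the $q_\psi$.

We can therefore choose $\psi$ so that $n_\psi$ and $n_{\psi/\ell}$ are distinct, are prime to $\ell$, satisfy (4), and have $(\ell-1)$-th powers congruent modulo $\ell^{k/4}$. One of them has logarithm $\gg k/\ell\gg RQ^{-5\varepsilon}$. By (4), $h\gtrsim NR^2$. $\square$

## 5 Proof of Proposition 2

Let $G=GL_2(\mathbb A_f)$, with $GL_2(\hat{\mathbb Z})$ of volume one. Let $U\subset GL_2(\hat{\mathbb Z})$ be the subgroup acting trivially on $\Gamma$.

The group $G$ acts unitarily on the limit over all levels of $\mathrm{Pic}^0(\mathbb Q)\otimes\mathbb C$. Let $v$ be the class of $D$. We normalize so that
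$$\langle gv,v\rangle=\langle T_gD,D\rangle/\deg T_g,$$
where $T_g$ is the correspondence attached to $UgU$. Put $\mathcal N=\langle D,D\rangle=\varphi(M)\langle D_0,D_0\rangle$.

Let $\mathbb L\subset\mathbb A_f^2\oplus\mathbb A_f^2$ be the inverse image of $\{(P,-P):P\in\Gamma\}$. Each $g\in G$ can be written as $B^{-1}A$, where $(x,y)\mapsto Ax+By$ maps $\mathbb L$ onto $\hat{\mathbb Z}^2$. Put
$$m(g)=|\det A|^{-1},\qquad n(g)=|\det B|^{-1}.$$
These are positive integers. For $z\in\hat{\mathbb Z}^\times$, define the measures
$$\nu=\frac{dg}{mn\operatorname{vol}U},\qquad\mu_z=\langle zgv,v\rangle\,\nu=\mu_z^+-\mu_z^-.$$

The lattice $\operatorname{Hom}(\mathbb L,\hat{\mathbb Z}^2)$ has additive volume $Q^{-2}\le\operatorname{vol}U$. Integrating $|\det A\det B|^{2+\varepsilon}$ over it gives
$$\nu(mn\le Z)\ll_\varepsilon Q^\varepsilon Z^{1+\varepsilon}.\tag{6}$$

Call $g$ *scalar at $p$* if $g_p\in\mathbb Q_p^\times GL_2(\mathbb Z_p)$. The following lemma is proved in the appendix.

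**Lemma 7** *Fix $0<\sigma<1/10$, and restrict the measures to $mn\le Q^{1+\sigma}$. For $2\le Y\le Q^2$, let $\mathcal S(Y)$ be sets of primes with $\sum_{p\in\mathcal S(Y)}\log p\ll\log Q\log Y$. If $v\ne0$, the following cannot all hold uniformly in $z$:*

1. *$\int(mn)^\sigma d\mu_z^+\lesssim\mathcal N$;*
2. *for $Y\le Q$, the $g$ that are not scalar at some prime $p\nmid N$ outside $\mathcal S(Y)$ have $\mu_z^+$-mass $\lesssim Y^{-\sigma}\mathcal N$;*
3. *$\mu_z^+(k\mid m)\lesssim k^{-2}\mathcal N$ for squarefree $k\le Q^{\sigma/2}$ prime to $N$ and to $\mathcal S(Q^2)$.*

**Proof of the proposition** Write $T_{zg}D=a_gD+D'$, with $D'$ effective and disjoint from $D$. An isogeny of degree $f$ changes $h(j)$ by at most $10+12\log f$ [Pazuki 19]. So for $mn\le Q^2$, Lemma 5 gives
$$\langle zgv,v\rangle\le\frac{a_g}{\deg T_g}\,\mathcal N+O(\beta),\qquad\beta=dd_0h/V_0.$$

The proposition amounts to $\mathcal N\lesssim Q\beta$. If this fails, then $\mathcal N\ge Q^{1+4\sigma}\beta$ along a subsequence, for some $0<\sigma<(1-\alpha)/10$. By (6), the term $O(\beta)$ then satisfies conditions 1 to 3. It remains to check them for the first term.

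That term is $\mathcal N$ times a sum with weights $1/(mn)$. The sum runs over the points $(E',\iota')$ of a central translate of $D$, together with a quasi-isogeny $E'\to E$ up to sign. The quasi-isogeny is recorded by the Tate module $\Lambda$ of $E'$, viewed as a lattice commensurable with the Tate module $\Lambda_0$ of $E$.

*The primes that occur.* Given a set of primes, consider the Galois automorphisms for which $E$ and its conjugate are linked by an isogeny of degree supported on that set. They form a subgroup containing the stabilizer of $j(E)$. A chain of such subgroups has length at most $\log_2d$.

So the primes dividing those degrees $\le Y$ of cyclic isogenies from $E$ to a conjugate form a set $\mathcal S(Y)$ of the required size.

In the tree of $p$-isogenies, the conjugates of $E$ are equidistant from a centre, as in [Elkies 04]. Hence they occupy at most $p^{\lfloor i/2\rfloor}$ vertices at distance $i$ from $E$.

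*The primes dividing $N$.* Fix $\Lambda$ away from $N$, and let $m,n$ now denote their $N$-parts. Let $\Gamma_0$ be the subgroup on which $\iota$ and $\iota'$ agree modulo $\Lambda+\Lambda_0$, and let $e$ be its index. Then $mn$ is $e^2$ times the $N$-part of $[\Lambda+\Lambda_0:\Lambda\cap\Lambda_0]$. For given $m,n$, at most $\lesssim\sqrt{mn}$ pairs $(\Lambda,\Gamma_0)$ occur.

For such a pair, $\iota'$ lies in a coset of
$$\mathcal A=\{\theta:\Gamma\to E'\mid\theta(\Gamma_0)\subset(\Lambda+\Lambda_0)/\Lambda\}.$$
The elements of $\mathcal A$ vanish on a common subgroup of index at most $|\mathcal A|$. By (1), only $O(|\mathcal A|^\alpha)$ members of the coset occur.

A proportion $\gtrsim1$ of the coset consists of injective maps, so (6) gives $\sum_{(\Lambda,\Gamma_0)}|\mathcal A|\lesssim mn$. By Hölder's inequality, there are $\lesssim(mn)^{(1+\alpha)/2}$ terms. Their sum with weights $(mn)^{\sigma-1}$, over $m,n$ dividing powers of $N$, is $\lesssim1$.

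*The other primes.* With the same weights, a prime $p\nmid N$ contributes a factor $1+O(p^{2\sigma-1})$ if $p\in\mathcal S(Q^2)$. Otherwise only scalars occur, and the factor is $1+O(p^{2\sigma-2})$. As $|\mathcal S(Q^2)|\ll\log^2Q$, the product is $\lesssim1$. This proves 1.

The terms in 2 have $mn>Y$, so 2 follows from 1. In 3, only scalars occur at the primes dividing $k$, so $k^2\mid m$. All three conditions hold, which contradicts Lemma 7. $\square$

## 6 Proof of Proposition 3

On the square of a curve, let $\Delta$ be the diagonal and $F$ the sum of the two fibre classes.

**Lemma 8** *Fix $\varepsilon>0$. For large $Q$ and $\rho\ge Q^{1+\varepsilon}$, the class $\rho F-\Delta$ is nef on $Y\times Y$, where $Y=X/S$.*

**Proof** Its pull-back to $X\times X$ is a sum of translates of $\rho F-\Delta$, so we may take $Y=X$. The genus $g$ is $\ll V_0\le Q^2$.

Suppose that an irreducible curve $C$ has $C\cdot\Delta>\rho\,C\cdot F$. Let $Z\subset X_\Gamma\times X_\Gamma$ be the union of its conjugates over $\mathbb Q$. On $X\times X$, put $m=Z\cdot F$.

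Adjunction and Hurwitz's formula give $Z^2\ge-2gm$. The Hodge index theorem then gives $(\rho-1)^2m^2\le2g(m^2+2gm)$. Hence $m\ll V_0Q^{-2\varepsilon}$.

Take a prime $\ell\nmid N$ with $\ell\ll\log N$. Being defined over $\mathbb Q$, the correspondence $Z$ commutes with $T=T_\ell$ on the Jacobian. So $(ZT-TZ)(x-x')$ is principal for $x,x'\in X$.

The gonality of $X$ is $\gg V_0$ [Abramovich 96], so this divisor is zero. (Gonality is used in a similar way in [Derickx-Stoll 25].) Therefore $ZT=TZ$ as correspondences.

This forces $C$ to be modular, as in [Clozel-Ullmo 03]. Indeed, consider the non-cuspidal $x$ such that $Z(x)$ contains a cusp, or such that the normalization of $Z$ ramifies over $x$. They form a finite set, stable under the transpose of $T$, so there are none. The same holds for the transpose of $Z$.

Thus $C$ is étale over both factors away from the cusps. It therefore comes from a primitive integral matrix $\gamma$ of determinant $n\le m$. We now count its fixed points.

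The cusps contribute $\lesssim Q\,(C\cdot F)$ to $C\cdot\Delta$.

For the other points, the projection formula reduces us to $X(N)$, where the degree is at least $n$. We must count the $\Gamma(N)$-classes of elliptic matrices of determinant $n$ that are congruent to $\pm\gamma$ modulo $N$.

Let $e$ be the largest divisor of $N$ modulo which $\gamma$ is scalar. If such matrices exist, then $e\le2\sqrt n$. There are $O(\sqrt n/e)$ possible traces, each giving $\lesssim\sqrt n/e$ classes under $SL_2(\mathbb Z)$. The centralizer of $\gamma$ in $SL_2(\mathbb Z/N)$ has order $\lesssim Ne^2$. So the count is $\lesssim nN$.

In total $C\cdot\Delta\lesssim Q\,(C\cdot F)$, which is a contradiction. $\square$

**Proof of the proposition** Let $V=V_0/|S|$, so that $V/\delta=QR\cdot Q^{o(1)}$. On $Y$ we have disjoint reduced divisors $D_1,\dots,D_r$ of degree $\delta$.

By Proposition 2, $\langle D_i,D_i\rangle\le\kappa\delta h$ for a rational number $\kappa=Q^{o(1)}/R$. Let $t$ be a large and sufficiently divisible integer. Put
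$$\rho=\frac V{1000\,\delta},\qquad a=\rho t,\qquad\tau=\frac t{100\max(1,\kappa\delta)}.$$
Since $\rho\kappa\gtrsim Q$, we may assume $r\le\rho\kappa$. Then $r\delta\tau\le a/100$.

Let $W_i$ be the space of functions on $Y\times Y$ that have poles bounded by $(a/V)\,j^*(\infty)$ in each variable and vanish to order $i$ on $\Delta$. Give it the norms
$$\|f\|_v=\sup_{x,y}|f(x,y)|_v\,\big(\max(1,|j(x)|_v)\max(1,|j(y)|_v)\big)^{-a/V}.$$
We compute normalized arithmetic degrees up to $o(t^3)$, as $t\to\infty$ with $Y$ fixed. Evaluation at points where $j$ is a root of unity shows that every subspace has $\widehat{\deg}\le0$.

**Lower bound for $\widehat{\deg}\,W_t$.** The space $W_0$ is spanned by monomials in $j(x),j(y)$ times functions from a fixed finite set. So $\widehat{\deg}\,W_0\ge0$.

The leading coefficient along $\Delta$ embeds $W_i/W_{i+1}$ in a space of dimension $O(a+iV)$. Evaluate this coefficient, in the coordinate $j$, at the infinitely many points where $j$ is $10^4+1/(6N)$ times a root of unity.

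Around such a point, $j$ is a coordinate on a disc of radius:

- $1$ at infinity;
- $|j|_v\,|6N|_v^3$ for $v\mid6N$;
- $\min(|j|_v,|j-1728|_v)$ elsewhere.

Cauchy's inequality bounds the slope of $W_i/W_{i+1}$ by $O((i+a/V)\log N)$. Since $a\le tV$, summing over $i<t$ gives
$$\widehat{\deg}\,W_t\ge-O(t^3V\log N).\tag{7}$$

**A quotient of $W_t$.** Let $\Sigma$ be the set of pairs $(x,y)$ of distinct points lying in the same $D_i$. Then $W_t$ surjects onto the jets at $\Sigma$ of order less than $\tau$ in each variable.

Indeed, by Lemma 8, the class $aF-t\Delta-\tau\sum_i D_i\times Y$ is ample. By Serre vanishing, $W_t$ surjects onto the sections over the thickened fibres. On each fibre the degree $a-t$ exceeds $\tau\delta$ by a positive multiple of $t$, so the remaining jets can be prescribed.

We now bound the degree of this quotient. Treat one $D_i$; the contributions of the $D_i$ add. Put
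$$I=\sum_{x\ne y}\lambda(x,y),\qquad J=-\sum_x\lambda(x,x)\qquad(x,y\in D_i).$$
By Lemma 5, $J-I\le\kappa\delta h$. By Lemma 6 and Proposition 1, $J\ge\delta h/7$. Hence $I\ge\delta h/8$.

Attach to each $x\in D_i$ a cluster of $\tau$ first variables and $\tau$ second variables. Let functions $f_k$ lift a basis of the quotient. Form the determinant of their values at all pairs (first variable, second variable) that belong to distinct clusters.

This determinant has degree $a(\delta-1)\tau$ in each variable. It vanishes to order at least:

- $t$, when a first and a second variable from distinct clusters meet;
- $(\delta-2)\tau$, when two variables of the same kind from distinct clusters meet;
- $(\delta-1)\tau$, when two variables of the same kind from one cluster meet.

Apply (3) in each variable in turn, and bound the contribution of the other zeros by Lemma 5(1). At finite places the integrals are averages over general points of the components.

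Now divide by the Vandermonde factors of the clusters, and let each cluster tend to its point. The limit is the determinant of the jets, which does not depend on the lifts. By the product formula, $D_i$ contributes to the degree at most
$$\tau^2\Big(4a\delta^2h/V-tI+\tau\big((\delta-1)J-(\delta-2)I\big)\Big).$$

The last term is the cost of differentiating, and Proposition 2 makes it small:
$$(\delta-1)J-(\delta-2)I\le\kappa\delta^2h+I.$$
With our choice of parameters, the contribution is at most $-\tau^2t\delta h/10$.

The kernel of the jet map has degree at most $0$. Comparing with (7), we get
$$r\delta h\ll V\log N\cdot\max(1,\kappa\delta)^2.$$
This is the proposition. $\square$

## 7 Appendix: proof of the analytic lemma

Assume conditions 1 to 3 of Lemma 7. Put $\theta=\sigma/20$ and $Z=Q^\theta$.

**A functional equation.** Put $\gamma(s)=(2\pi)^{-s}\Gamma(1+s)$. We use the theorem of [Godement-Jacquet 72] in the following form. Let $\pi$ be cuspidal of weight two, and let $\phi$ be a Schwartz function on $M_2(\mathbb A_f)$. Then
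$$\gamma(s)\int\phi(A)|\det A|^{1+s}\pi(A)\,dA$$
is $\gamma(s)L(\frac12+s,\pi)$ times an exponential polynomial. Up to a constant of modulus one, it equals $\gamma(-s)\int\hat\phi(A)|\det A|^{1-s}\pi(A)^{-1}dA$.

Apply this in both variables to the integral of
$$|\det A|^{1+s}|\det B|^{1+s'}\langle zAw,Bv\rangle$$
over $\operatorname{Hom}(\mathbb L,\hat{\mathbb Z}^2)$, where $w$ is a combination of Hecke translates of $v$.

For fixed $g=B^{-1}A$, the pairs $(A,B)$ are the integral left multiples of the primitive pair. This produces two zeta factors. The dual lattice is $\operatorname{Hom}(\hat{\mathbb Z}^2,\mathbb L)$. Its primitive pair over $g$ has invariants $n/Q$ and $m/Q$, as one sees by comparing volumes.

Put $H(s,s')=\int m^{-s}n^{-s'}\langle zgw,v\rangle\,d\nu$. It follows that
$$\Xi(s,s')=Q^{(s+s')/2}\gamma(s)\gamma(s')\,\zeta(1+s+s')\,\zeta(2+s+s')\,H(s,s')$$
is entire and decays rapidly in vertical strips. Using (K) for the second equality, we have
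$$\Xi(s,s')=\Xi(-s',-s),\qquad\Xi(0,s')=0.\tag{8}$$

**There is little mass near $mn=Q$.** Let $W$ be the inverse Mellin transform of $s\gamma(s)^2\zeta(1+2s)\zeta(2+2s)$. With $\xi$ now denoting Riemann's function, this expression is a positive multiple of
$$4^{-s}\,\xi(1+2s)\,\xi(2+2s)\,\frac{\Gamma(1+s)}{\Gamma(\frac32+s)}\,\frac1{(1+s)(1+2s)}.$$
Apart from the dilation $4^{-s}$, each factor is the Mellin transform of a nonnegative function. So $W>0$. Moreover $W(x)\asymp\sqrt x$ for $x\le1$, and $W$ decays rapidly.

Take $w=v$. The function $s(Z^s+Z^{-s})\,\Xi(s,s)$ is odd, so its integral along a vertical line vanishes. This gives
$$\int\big(W(mn/QZ)+W(mnZ/Q)\big)\,d\mu_z=0.$$
Condition 1 then implies
$$\int_{mn\le QZ}(mn/Q)^{1/2}\,d|\mu_z|\lesssim Z^{-18}\mathcal N.\tag{9}$$

**Twisted identities.** For $\ell\nmid N$, let $T_\ell$ and $S_\ell$ be the usual Hecke operators, and put $c_\ell(u)=(1-\ell^{-1-u})(1-\ell^{-2-u})$. Let $H^{(\ell)}$ be the part of $H$ where $\ell\mid m$. The Hecke recursion gives
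$$T_\ell H=\big(\ell^{-s}S_\ell+\ell^{1+s}(1-c_\ell(s+s'))\big)H+\ell^{1+s}c_\ell(s+s')\,H^{(\ell)}.\tag{10}$$
The operator $S_\ell$ merely translates $z$.

Let $1/\log Q\le t\le\theta$. Let $k\le Z^{1/100}$ be a product of boundedly many distinct primes as in condition 3, each at least $Q^{2c'}$ for a fixed $c'>0$. Take
$$w=\prod_{\ell\mid k}\big(T_\ell-S_\ell-\ell(1-c_\ell(t))\big)v.$$

Let $P$ be the even polynomial of degree six with $P(0)=1$ that vanishes at $t/2$ and $(1\pm t)/2$. By (8),
$$\int_{(2)}\big(\Xi(u,u+t)+\Xi(u-t,u)\big)P(u)\,\frac{du}u=0.$$

Expand this using (10). The range $mn>QZ$ is negligible. The range $Q/Z<mn\le QZ$ is bounded by (9). For $mn\le Q/Z$, move the contour to $\operatorname{Re}u=-3/4$ and use (9) again. Only the residues at $u=0$ remain, with an error $O(Z^{-10}\mathcal N)$.

To state the result, integrate over $mn\le Q/Z$ and define the following functions of $z$:
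$$\Psi(t)=-\int(m/Q)^t\,d\mu_z,\qquad\Phi_k(t)=k\int_{k\mid m}n^{-t}\,d\mu_z^-\quad(k>1).$$
Let $\|\cdot\|$ be the supremum over $z$. Put
$$b_\ell=(1-\ell^{-t})(1+\ell^tS_\ell),\qquad\mathcal E=Q^{-c'}\mathcal N.$$

In (10), our choice of $w$ turns the coefficient of $H$ into $0$ at $(0,t)$, and into $b_\ell+O(1/\ell)$ at $(-t,0)$. Condition 3 removes $\mu_z^+$ from the twisted terms. Also $(m/Q)^t\le Z^{-t}n^{-t}$. We obtain
$$\Phi_k=\vartheta\prod_{\ell\mid k}(b_\ell+o(1))\,\Psi+O\Big(3^{\omega(k)}k^tZ^{-t}\max_{1\ne k'\mid k}\|\Phi_{k'}\|\Big)+O(\mathcal E).\tag{11}$$
Here $\vartheta\asymp1$, and $\vartheta=1+o(1)$ when $t\to0$.

**Convexity.** The next step resembles Bernstein's theorem that absolutely monotone functions are analytic. Put
$$c=\theta/10^4,\quad x_i=10\cdot100^i/c,\quad I=\lceil2/c\rceil,\quad c'=1/(2x_{I+1}).$$
Fix an admissible prime $\ell_0\asymp Q^c$. We claim that $\|\Phi_{\ell_0}(0)\|\ll\mathcal E$.

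Suppose that the ratio is unbounded. Write $t=x/\log Q$ and $f(x)=\log\|\Phi_{\ell_0}(t)\|$. All slopes of $f$ lie in $[-1,0]$.

For $1\le i\le I$, let $k$ be a product of $r=cx_i$ admissible primes of size $\asymp Q^{1/x_{i+1}}$. Take $x\in\{x_{i-1},x_i,x_{i+1}\}$, and put $y=x/x_{i+1}$.

Apply (11) to the divisors of $\ell_0k$. This bounds its middle term by
$$O(9^re^{6cx-\theta x}\|\Psi\|+\mathcal E)=O(y^re^{-8000cx}\|\Psi\|+\mathcal E).$$

Moreover $\|b_{\ell_0}\Psi\|\ge\|\Psi\|$. For $\ell\mid k$, the operator $b_\ell$ multiplies the norm of a nonnegative function by a factor between $(1-o(1))y$ and $3y$. Hence
$$\tfrac12y^r\|\Phi_{\ell_0}\|\le\|\Phi_{\ell_0k}\|\le2(3y)^r\|\Phi_{\ell_0}\|.$$

But $\log\|\Phi_{\ell_0k}\|$ is convex in $x$. So the slope of $f$ on $[x_i,x_{i+1}]$ exceeds its slope on $[x_{i-1},x_i]$ by at least
$$\frac{r\log(100/3)-\log4}{x_i}-\frac{r\log300+\log4}{99x_i}\ge c.$$
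Over $I$ steps the slope increases by at least $2$. This is impossible, and the claim follows.

Now apply (11) with $k=\ell_0$ and $t=c'/2$. It gives $\|\Psi(t)\|\ll\mathcal E$. Together with condition 1 and (9), this yields
$$\int_{mn\le QZ}m^{c'/2}\,d|\mu_z|\lesssim\mathcal N.\tag{12}$$

**The small primes.** Fix $u>0$, small in terms of $\theta$. Put $Y=Z^{1/4}$ and $Y_1=Q^u$.

Let $\mathcal S$ consist of the primes $p\nmid N$ that lie in $\mathcal S(Y_1)$ or are at most $100$. Let $\mathcal R$ be the set of integers prime to $N$ and to $\mathcal S$. Put
$$w=\sum_bT_bv/b,$$
where $b\le Y$ runs over the integers composed of primes of $\mathcal S$.

With $\epsilon=1/\log\log Q$, we have $\sum_{p\in\mathcal S}p^{\epsilon-1/2}\ll\sqrt u\,\epsilon\log Q$. By the Ramanujan bound and Rankin's trick, the eigenvalues of $\sum_b T_b/b$ are asymptotic to the full Euler products over $\mathcal S$. These are $Q^{o(1)}$, so $\|w\|^2\gtrsim\mathcal N$.

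Every $\pi$ occurring in $v$ has conductor dividing $Q$. Indeed, it is the twist by a character modulo $M$ of a form of level $MN$ with nebentypus modulo $N$. Move a contour to $\operatorname{Re}s=-1/2$ and use (K). This shows that
$$\sum_{(a,N)=1}e^{-a/QY}\,T_a/a$$
acts on such a $\pi$ by a scalar of size $\lesssim Y^{-1/2}$.

Apply this operator to $v$ and pair with $w$. The terms with $a>QY^2$ are negligible. In the others, write the pairs of matrices as left multiples of primitive pairs, by a matrix of determinant $e$ composed of primes of $\mathcal S$. By (12), the terms with $a>Y_1$ have total absolute value
$$\lesssim\mathcal N\,Y_1^{-c'/2}\sum_e\sigma_1(e)\,e^{c'/2-2}\lesssim\mathcal N\,Y_1^{-c'/2}.$$
So we may change their weights by bounded amounts. We obtain
$$\sum_{a\in\mathcal R,\ a\le Y_1}\langle T_aw,w\rangle/a=o(\|w\|^2).\tag{13}$$

Consider the measure $\mu'=\|w\|^{-2}\langle gw,w\rangle\,dg/(mn)$ on the factor of $G$ away from $N$ and $\mathcal S$, restricted to $m,n\le Y$.

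- The maximal compact subgroup has mass $1$.
- The other scalar elements have total variation at most $0.03$.
- By condition 2, the positive part of the rest has mass $o(1)$.

By (13), the negative part has mass at least $0.9$ on $\{n=1,\ m\le Y_1\}$. It has the same mass on the inverse set.

Put $\Theta(y)=\sum_{e\in\mathcal R,\,e\le y}\sigma_1(e)/e^2$. By Mertens' theorem, $\Theta(Y)\le C\,\Theta(\sqrt Y)$ with $C$ absolute. As $u$ is small, some $y\in[\sqrt Y,Y]$ satisfies $\Theta(y/Y_1)\ge\frac34\Theta(y)$. Then
$$0\le\|w\|^{-2}\Big\|\sum_{a\in\mathcal R,\ a\le y}\frac{T_aw}a\Big\|^2=\int\Theta\Big(\frac y{\max(m,n)}\Big)d\mu'\le\big(1.03-1.35+o(1)\big)\,\Theta(y).$$
The right side is negative. This contradiction proves Lemma 7. $\square$
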